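\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Non-Leray--Hopf solutions in all supercritical spaces]{Non-Leray--Hopf solutions in all supercritical spaces for stochastic hyper-viscous Navier--Stokes equations in high dimensions}
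\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes equations on $\T^d$ with dissipation $(-\Delta)^\alpha$ and additive noise, which may vanish. Above the Lions exponent $(d+2)/4$ Leray--Hopf solutions are unique, and above $(d+2)/2$ all weak solutions are unique. In between, uniqueness is expected to fail in every space that is supercritical for the Lady\v{z}henskaya--Prodi--Serrin (LPS) scaling, but convex integration has reached the critical line only at its endpoints. We prove the expected statement in all large dimensions on asymptotically two thirds of this range, namely for $c_0d\le\alpha<(d+2)/2$ with any $c_0>1/3$. Every $L^2$ datum has a continuum of probabilistically strong non-Leray--Hopf solutions, each lying in all supercritical spaces $L^\gamma_tL^p_x$ at once. They are built on a nonzero self-similar solution of the unforced equations that starts from rest and is singular at a single point of space-time. The proof uses concentration of measure for Fourier triads instead of convex integration.
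\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
On the torus $\T^d=[-\pi,\pi]^d$, consider
\begin{equation}\label{SNS}
\begin{cases}
\mathrm du+\big((-\Delta)^\alpha u+\div(u\otimes u)+\nabla P\big)\dd t=\mathrm dW,\\
\div u=0,\qquad u(0)=u_0 .
\end{cases}
\end{equation}
The viscosity has been scaled to one. The datum $u_0\in L^2_\sigma$ is deterministic, and $W$ is a Wiener process in $H^d_\sigma$ on a filtered probability space. The subscript $\sigma$ means divergence-free and mean-free. We allow $W=0$.

When $\alpha\ge(d+2)/4$, Leray--Hopf solutions are unique by the theorem of Lions \cite{Lions}. One then asks how much integrability forces a weak solution to be the Leray--Hopf solution. The scaling of the equations suggests that the dividing surface is the boundary of the supercritical regime
\begin{equation}\label{S}
\mathcal S:=\Big\{(s,\gamma,p)\in[0,\infty)\times[1,\infty]^2:\ \frac{2\alpha}\gamma+\frac dp>2\alpha-1+s\Big\}
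\end{equation}
for the spaces $L^\gamma_tW^{s,p}_x$. For $\alpha=1$ and $s=0$ this boundary is the LPS line, and the uniqueness theory goes back to \cite{FJR}. Cheskidov and Luo \cite{CL22} conjectured that every supercritical space contains solutions that are not Leray--Hopf. Li, Qu, Zeng and Zhang \cite{LQZZ} posed the corresponding question for hyper-viscous flows.

Convex integration, brought to viscous fluids by Buckmaster and Vicol \cite{BV}, gives non-uniqueness in $C_tL^2_x$ below the Lions exponent \cite{BCV,LT} and sharp results near the endpoints of the LPS line \cite{CL22,CL23}. For $d=3$ and $5/4\le\alpha<2$, both endpoints were reached in \cite{LQZZ}. Cao, Zeng and Zhang \cite{CZZ} obtained the same regimes with noise and arbitrary $L^2$ data; earlier stochastic results include \cite{HZZ,CDZ}. In the plane of $(1/\gamma,1/p)$, the regimes of \cite{LQZZ,CZZ} leave out the triangle spanned by the two endpoints and $(1/2,1/2)$. The authors of \cite{LQZZ} expect non-uniqueness there, and attribute the gap to the $L^2_{t,x}$ scaling of the method.

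Another approach relies on instability \cite{JS,ABC}. It reaches the interior of the LPS line for singular forces \cite{MS} and, when $d=3$ and $\alpha=1$, for special singular data \cite{HWY,CIJP,HQSZ}. In these works the datum or the force supplies the energy at every scale. Beyond the Lions exponent an $L^2$ datum is subcritical and cannot do so. A third approach, due to Coiculescu and Palasek \cite{CP}, lets each scale be generated by the viscous decay of a finer one. It was adapted to hyper-viscosity with rough data in \cite{CLY}. Cheskidov, Dai and Palasek \cite{CDP} used it to obtain instantaneous Type I blow-up from smooth data, at the endpoint $p=\infty$; see \cite{CDP2} for shell models. We know of no published construction that approaches the interior of the LPS line beyond the Lions exponent, with finite-energy data and no singular force.

In this paper we obtain the entire regime $\mathcal S$ in high dimensions, for an interval of exponents $\alpha$ whose length is proportional to $d$.

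\subsection{Formulation of main results}

\begin{definition}\label{def}
A probabilistically strong and analytically weak solution of \eqref{SNS} is an adapted process $u$, continuous in time with values in divergence-free and mean-free distributions, such that almost surely $u\in L^2_{\rm loc}([0,\infty);L^2_x)$ and
\[
\langle u(t),\varphi\rangle=\langle u_0+W(t),\varphi\rangle+\int_0^t\langle u\otimes u,\nabla\varphi\rangle-\langle u,(-\Delta)^\alpha\varphi\rangle\dd s
\]
for all $t\ge0$ and all smooth divergence-free $\varphi$.
\end{definition}

Put $\Lambda=(-\Delta)^\alpha$, and let
\[
z(t):=e^{-t\Lambda}u_0+Z(t),\qquad Z(t):=\int_0^te^{-(t-s)\Lambda}\dd W(s)
\]
be the solution of the linear equation. The paths of $Z$ are continuous in $H^d$. Throughout we use the exponents
\begin{equation}\label{exps}
N:=2\alpha,\qquad \ell:=d+2-N,\qquad \delta:=\frac\ell N,\qquad \beta:=\frac{1-\delta}2=1-\frac{d+2}{2N}.
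\end{equation}

\begin{theorem}\label{main}
For every $c_0>1/3$ there is $d_0$ such that the following holds whenever
\begin{equation}\label{range}
d\ge d_0,\qquad c_0d\le\alpha<\frac{d+2}2 .
\end{equation}
For every $u_0\in L^2_\sigma$ and $x_0\in\T^d$, \eqref{SNS} has a solution $u$ in the sense of Definition \ref{def} such that, almost surely,
\begin{equation}\label{reg}
u-z\in L^\gamma(0,T;W^{s,p}_x)\qquad\text{for all }(s,\gamma,p)\in\mathcal S\text{ and all }T<\infty,
\end{equation}
and
\begin{equation}\label{atom}
t^{2\beta}|u(t,x)|^2\dd x\rightharpoonup E_0\,\delta_{x_0}\qquad\text{as }t\downarrow0 .
\end{equation}
Here $\delta_{x_0}$ is the Dirac mass at $x_0$, and $E_0>0$ depends only on $d$ and $\alpha$.
\end{theorem}

Since $\beta>0$, the energy of $u$ is unbounded near $t=0$, so $u$ is not Leray--Hopf. Theorem \ref{main} identifies the LPS line as the threshold for uniqueness at every one of its points.

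\begin{corollary}\label{cor}
Assume \eqref{range}, and let $u_0\in L^2_\sigma$ and $\gamma,p\in[1,\infty]$.
\begin{enumerate}
\item[(i)] If $2\alpha/\gamma+d/p>2\alpha-1$, then \eqref{SNS} has a continuum of non-Leray--Hopf solutions with paths in $L^\gamma_{\rm loc}([0,\infty);L^p_x)$. Their laws are mutually singular.
\item[(ii)] If $2\alpha/\gamma+d/p<2\alpha-1$, then \eqref{SNS} has at most one solution with paths in this space.
\end{enumerate}
\end{corollary}

Behind these results is an exact solution of the unforced equations in the whole space.

\begin{theorem}\label{selfsim}
Assume \eqref{range}. There is a nonzero smooth divergence-free field $V$ on $\R^d$ such that
\begin{equation}\label{U}
U(t,x)=t^{-1+1/N}\,V(t^{-1/N}x)
\end{equation}
is a weak solution of $\partial_tU+\Lambda U+\div(U\otimes U)+\nabla P=0$ with zero initial datum. It satisfies
\begin{equation}\label{ptw}
|U(t,x)|\lesssim t^\delta\,(t^{1/N}+|x|)^{-d-1}
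\end{equation}
and lies in $L^\gamma(0,T;W^{s,p}(\R^d))$ for all $(s,\gamma,p)\in\mathcal S$ and $T<\infty$.
\end{theorem}

\begin{remark}
(i) Theorem \ref{selfsim} describes a phenomenon that needs strong dissipation. We have $\|U(t)\|_2=t^{-\beta}\|V\|_2$, and the energy must strictly decrease for $t>0$. So no such solution exists at or below the Lions exponent. For semilinear heat equations, self-similar solutions with zero datum were found by Haraux and Weissler \cite{HW}; see \cite{GH} for higher order equations.

(ii) The upper limit in \eqref{range} cannot be raised. For $\alpha>(d+2)/2$, the proof of Corollary \ref{cor}(ii) applies with $\gamma=p=2$ and shows that all weak solutions are unique.

(iii) We do not settle the question for $d=3$, nor for $\alpha$ between $(d+2)/4$ and $d/3$, and we do not compute $d_0$. Remark \ref{third} explains why the method stops at $d/3$.
\end{remark}

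\subsection{Strategy of the proof}
In Fourier variables, the mode $k$ of a solution starting from rest is created by the triads $k=p+q$. For a self-similar solution and $|k|=1$, the accumulated effect of a triad has the weight
\[
\frac{(|p||q|)^{1-\ell}}{|p|^N+|q|^N}\dd p .
\]
Let $d\to\infty$ with $\ell/d\to\theta$. Then this measure concentrates exponentially fast on isosceles triangles whose ratio of base to leg is $2a$, where $a^2=\theta/(1+\theta)$. The condition $\alpha>d/3$ corresponds to $2a<1$. In that case the mode $k$ is fed by strictly higher frequencies. Their lifetime is exponentially shorter than its own, so it receives its amplitude almost instantly and then decays linearly.

For a field with one axis of symmetry, what remains is an equation $\phi=\mathcal T(\phi,\phi)$ for the angular profile, which is an odd function of one variable. Here
\[
\mathcal T(\phi,\phi)(x)=x\,\E\big[\phi(bY+ax)\,\phi(bY-ax)\big],\qquad b=\sqrt{1-a^2},
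\]
and $Y$ is a standard Gaussian variable. This equation has no small parameter. However, the expectation is a Gaussian factor times an autocorrelation, so $\mathcal T$ produces positive spectral measures. It also contracts their tails when $2a<1$. This yields an invariant compact convex set, with enough room to absorb the errors at finite $d$.

Finally, the interactions between equal frequencies are exponentially weaker than the dominant ones. As a result $U$ is a small multiplier from $\dot H^{d/6}$ to $\dot H^{-d/6}$. The datum and the noise can then be added by Kato's scheme \cite{Kato}, which is causal and so gives adapted solutions.

The idea of generating each scale from finer ones comes from \cite{CP,CDP}. The concentration of triads as $d\to\infty$ appears in the physics literature in \cite{FFR}, and the similarity of high order viscosity to a sharp cutoff in \cite{Frisch}. Pointwise norms on the Fourier side go back to \cite{LJS}.

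\medskip\noindent{\bf Organization.}
Section \ref{sec2} states the main construction, Proposition \ref{key}, and deduces the results above from it. Section \ref{sec3} reduces the construction to a scalar equation and analyzes the triads. Section \ref{sec4} treats the limit map. Section \ref{sec5} proves Proposition \ref{key}.

\medskip\noindent{\bf Notations.}
We write $\|\cdot\|_p$ for the spatial $L^p$ norm and $\mathbb P$ for the Leray projection. On $\R^d$, $\hat v(\xi)=\int e^{-ix\cdot\xi}v\dd x$. On $\T^d$, $v=\sum_kv_ke^{ik\cdot x}$ and $\|v\|_{\dot H^r}^2=\sum_{k\ne0}|k|^{2r}|v_k|^2$. For dyadic $\lambda\ge1$, $\Delta_\lambda$ is a smooth projection to frequencies of size $\lambda$, and $P_{\ge\lambda}$ is the sharp projection to frequencies of size at least $\lambda$. Constants may depend on $d$ and $\alpha$ in Section \ref{sec2}, but not in Sections \ref{sec3}--\ref{sec5}.

\section{Main construction}\label{sec2}

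On $\R^d$ or $\T^d$, let
\[
\B(v,v')(t):=-\int_0^te^{-(t-s)\Lambda}\,\mathbb P\div(v\otimes v')(s)\dd s .
\]
We use the standard bounds for the kernel $K_t$ of $e^{-t\Lambda}\mathbb P\div$:
\begin{equation}\label{kernel}
|K_t(x)|\lesssim(t^{1/N}+|x|)^{-d-1},\qquad
\|K_t*F\|_{\dot H^r}\lesssim t^{\beta-1-r/N}\|F\|_1\quad(r\ge0).
\end{equation}
Testing with Fourier modes shows that, for $u\in L^2_{t,x}$, the identity in Definition \ref{def} is equivalent to
\begin{equation}\label{mild}
u=z+\B(u,u).
\end{equation}
For any unit vector $k$, set
\[
\cJ:=\int_{\R^d}\big(|\xi|\,|k-\xi|\big)^{-2d/3}\dd\xi<\infty .
\]

\begin{proposition}[Main construction]\label{key}
Let $c_0>1/3$. If $d_0$ is large and \eqref{range} holds, there are $A>0$ and a nonzero real divergence-free $V\in L^2(\R^d)$ such that the field \eqref{U} solves $U=\B(U,U)$ and
\begin{equation}\label{Fbound}
(2\pi)^{-d}|\hat U(t,\xi)|\le A\,|\xi|^{1-\ell}\min\{1,(t|\xi|^N)^{-1}\},\qquad A\cJ\le\frac1{100}.
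\end{equation}
\end{proposition}

We assume this for the rest of the section. Note that $\|U(t)\|_2^2=t^{\delta-1}\|V\|_2^2$ is integrable at $t=0$. Thus $\hat U(t,\cdot)$ is continuous, and $|\hat U(t,\xi)|\lesssim t^\delta|\xi|$. By enlarging $d_0$ we may also assume
\begin{equation}\label{Nlarge}
N>\tfrac23d+2,\qquad\text{or equivalently}\qquad N>2\ell+2 .
\end{equation}

\subsection{Proof of Theorem \ref{selfsim}}
The following lemma applies on both $\R^d$ and $\T^d$.

\begin{lemma}\label{boot}
Let $u=z+\B(u,u)$ on $(0,T]$, and let $\kappa_*\ge0$. Suppose that $\|u(t)\|_2\lesssim t^{-\beta}$ and $\|P_{\ge\lambda}z(t)\|_2\lesssim t^{-\beta}(1+\lambda^Nt)^{-\kappa_*}$. Then
\begin{equation}\label{block}
\|\Delta_\lambda(u-z)(t)\|_1\lesssim\lambda^{1-\ell}(1+\lambda^Nt)^{\delta-1-\kappa_*}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\|P_{\ge\lambda}u(t)\|_2\lesssim t^{-\beta}(1+\lambda^Nt)^{-\kappa}$, which is true for $\kappa=0$. Since $\|\Delta_\lambda(u\otimes u)\|_1\lesssim\|u\|_2\|P_{\ge\lambda/8}u\|_2$, we get
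\[
\|\Delta_\lambda(u-z)(t)\|_1\lesssim\lambda\int_0^te^{-c(t-s)\lambda^N}s^{\delta-1}(1+\lambda^Ns)^{-\kappa}\dd s
\lesssim\lambda^{1-\ell}(1+\lambda^Nt)^{\delta-1-\kappa}.
\]
As $d/2+1-\ell=N\beta$, Bernstein's inequality gives $\|\Delta_\lambda(u-z)(t)\|_2\lesssim t^{-\beta}(\lambda^Nt)^{-\beta-\kappa}$ for $\lambda^Nt\ge1$. So the assumption holds with $\min\{\kappa+\beta,\kappa_*\}$ in place of $\kappa$. After finitely many steps it holds with $\kappa_*$.
\end{proof}

Apply the lemma to $U$, with $z=0$ and arbitrary $\kappa_*$. It shows that $\|\Delta_\lambda V\|_1$ decays faster than any power of $\lambda$, so $V$ is smooth.

To prove the decay, let $m_r(R)=\|V\|_{L^r(|x|>R)}$ for $r=2,\infty$. Both tend to zero as $R\to\infty$, because $V\in L^2$ and, by \eqref{Fbound}, $\hat V\in L^1$. In the identity $V=\B(U,U)(1)$, split $(U\otimes U)(s,y)$ at $|y|=R$. By \eqref{kernel}, the inner part contributes $O(|x|^{-d-1})$ for $|x|>2R$. The outer part has $L^1$ norm at most $s^{\delta-1}m_2(R)^2$, and it is $O(m_\infty(R)^2)$ in $L^\infty$ when $s\ge1/2$. Hence
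\[
m_2(2R)\lesssim m_2(R)^2+R^{-d/2-1},\qquad
m_\infty(2R)\lesssim m_\infty(R)^2+m_2(R)^2+R^{-d-1}.
\]
Iterating from a large $R$ gives first $m_2(R)\lesssim R^{-d/2-1}$ and then $m_\infty(R)\lesssim R^{-d-1}$. This is \eqref{ptw}.

Thus $V$ lies in every $W^{s,p}$, and $\|U(t)\|_{W^{s,p}}\lesssim t^{-(N-1+s-d/p)/N}$ for $t\le T$. This bound is in $L^\gamma(0,T)$ when $(s,\gamma,p)\in\mathcal S$. Finally, $U\in L^2_{t,x}$ and $U=\B(U,U)$ show that $U$ is a weak solution with zero datum. \qed

\subsection{Proof of Theorem \ref{main}}
By translation we may take $x_0=0$. Let
\[
\bar U(t,x):=\sum_{j\in\mathbb Z^d}U(t,x+2\pi j).
\]
By \eqref{ptw}, $|\bar U-U|\lesssim t^\delta$ on $[-\pi,\pi]^d$. The Fourier coefficients are $\bar U_k=(2\pi)^{-d}\hat U(t,k)$, and $\bar U_0=0$. Set
\[
\sigma:=1-\frac{d/3+1}N,\qquad \varrho:=\frac d{6N}.
\]
By \eqref{Nlarge} and $N<d+2$,
\begin{equation}\label{ineqs}
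\tfrac12<\sigma<1,\qquad 1-\sigma-\varrho>\tfrac16,\qquad \sigma-\varrho=\beta,\qquad \beta-\varrho>\tfrac1N,\qquad 2\varrho<1 .
\end{equation}

\begin{lemma}\label{mult}
There is $t_0>0$ such that, for $t\le t_0$ and mean-free $v$,
\[
\|\bar U(t)\otimes v\|_{\dot H^{-d/6}}\le\tfrac1{50}\,t^{-\sigma}\|v\|_{\dot H^{d/6}} .
\]
\end{lemma}

\begin{proof}
Since $1-\ell-N\sigma=-2d/3$, \eqref{Fbound} gives $t^\sigma|\bar U_k|\le A|k|^{-2d/3}$. For $j\ne0$ let
\[
S_t(j):=|j|^{d/3}\sum_{k\ne0,j}t^\sigma|\bar U_{k-j}|\,|k|^{-2d/3}
\le A\,|j|^{d/3}\sum_{k\ne0,j}\big(|k-j|\,|k|\big)^{-2d/3}.
\]
The right side is a Riemann sum of mesh $1/|j|$ for $A\cJ$. It converges to $A\cJ$ as $|j|\to\infty$, because the two singularities and the tail are integrable powers. So $S_t(j)\le1/50$ for all $t$, except for finitely many $j$. For each of these, $S_t(j)\to0$ as $t\to0$ by dominated convergence. Hence $\sup_jS_t(j)\le1/50$ for small $t$.

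Now write $|v_j||v'_k|=|v_j|(|j|/|k|)^{d/3}\cdot|v'_k|(|k|/|j|)^{d/3}$ and apply the Cauchy--Schwarz inequality:
\[
t^\sigma\sum_{j,k\ne0}|\bar U_{k-j}||v_j||v'_k|\le\tfrac1{50}\|v\|_{\dot H^{d/6}}\|v'\|_{\dot H^{d/6}} .
\]
The lemma follows by duality.
\end{proof}

\noindent{\bf Local solution.}
The field $u=\bar U+v$ solves \eqref{mild} if
\begin{equation}\label{veq}
v=z+\mathfrak e+\B(\bar U,v)+\B(v,\bar U)+\B(v,v),\qquad \mathfrak e:=\B(\bar U,\bar U)-\bar U .
\end{equation}
Periodizing $U=\B(U,U)$ shows that $\mathfrak e=-\int_0^tK_{t-s}*G(s)\dd s$, where
\[
G=\bar U\otimes\bar U-\sum_j(U\otimes U)(\cdot+2\pi j).
\]
By \eqref{ptw}, $\|G(s)\|_1\lesssim1+\|U(s)\|_1\lesssim s^{-1/N}$ for $s\le1$. So \eqref{kernel} and \eqref{ineqs} show that $\mathfrak e$ is bounded in $\dot H^{d/6}$ on $(0,1]$.

For $T_0\le\min\{t_0,1\}$, let $\|v\|_X:=\sup_{0<t\le T_0}t^\varrho\|v(t)\|_{\dot H^{d/6}}$. From $|k|^{d/3+1}e^{-t|k|^N}\le t^{\sigma-1}$ we have
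\[
\|K_t*F\|_{\dot H^{d/6}}\le t^{\sigma-1}\|F\|_{\dot H^{-d/6}} .
\]
By \eqref{ineqs}, $\int_0^1(1-s)^{\sigma-1}s^{-\sigma-\varrho}\dd s\le8$. Lemma \ref{mult} and the embedding $\dot H^{d/6}\subset L^3$ therefore give
\[
\|\B(\bar U,v)+\B(v,\bar U)\|_X\le\tfrac13\|v\|_X,\qquad
\|\B(v,v')\|_X\lesssim T_0^\beta\|v\|_X\|v'\|_X .
\]
Let $\mathfrak t:=T_0\wedge\inf\{t:\|Z(t)\|_{\dot H^{d/6}}\ge1\}$, a positive stopping time. Replace $Z$ in \eqref{veq} by $Z(\cdot\wedge\mathfrak t)$. Then $\|z+\mathfrak e\|_X\lesssim1+\|u_0\|_2$. For a small deterministic $T_0$, the Picard iteration for \eqref{veq} converges in $X$. Its iterates are adapted, and so is the limit. We obtain a solution of \eqref{mild} on $(0,\mathfrak t]$ with
\[
\|u(t)-\bar U(t)\|_2\lesssim t^{-\varrho}.
\]
Since $\varrho<\beta$, this and \eqref{U} give \eqref{atom} with $E_0=\|V\|_2^2$.

\medskip\noindent{\bf Continuation.}
At time $\mathfrak t$ we have $u(\mathfrak t)\in L^2_\sigma$. By \eqref{kernel} with $r=0$, the equation for $y=u-Z$ is locally well-posed in $C_tL^2_x$, path by path. The usual energy estimate
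\[
\frac{\mathrm d}{\mathrm dt}\|y\|_2^2\lesssim\|\nabla Z\|_\infty(\|y\|_2+\|Z\|_2)\|y\|_2
\]
shows that its solution is global. On each interval $[0,t]$, the resulting $u$ is a measurable function of $Z|_{[0,t]}$. Moreover $\|u(t)\|_2\lesssim t^{-\beta}$ on each $(0,T]$, with a random constant, and $2\beta<1$. So $u$ is a solution in the sense of Definition \ref{def}.

\medskip\noindent{\bf Regularity.}
As $N\delta=\ell\le d$, we have $\|P_{\ge\lambda}z(t)\|_2\lesssim e^{-t\lambda^N}+\lambda^{-N\delta}$. Thus Lemma \ref{boot} applies with $\kappa_*=\delta$. By \eqref{block} and Bernstein's inequality,
\[
\|\Delta_\lambda(u-z)\|_{L^\gamma(0,T;W^{s,p})}\lesssim\lambda^{s+d-d/p+1-\ell-N/\gamma}\log(2\lambda)
=\lambda^{s+N-1-d/p-N/\gamma}\log(2\lambda).
\]
The exponent is negative for $(s,\gamma,p)\in\mathcal S$. Summing over $\lambda$ proves \eqref{reg}. \qed

\subsection{Proof of Corollary \ref{cor}}
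(i) The process $Z$ is locally bounded in time with values in $L^\infty_x$. The term $e^{-t\Lambda}u_0$ is bounded in $L^p$ for $p\le2$. For $p>2$ its norm is $O(t^{-(d/2-d/p)/N})$, which is in $L^\gamma(0,T)$ because $d/2-d/p<N-1-d/p<N/\gamma$. So all the solutions of Theorem \ref{main} lie in the required space. By \eqref{atom}, different points $x_0$ give mutually singular laws.

(ii) Let $u_1,u_2$ be two solutions in this space, and let $F=u_1\otimes u_1-u_2\otimes u_2\in L^1_{t,x}$. Primes denote conjugate exponents. By \eqref{kernel}, $\|K_t\|_{p'}\lesssim t^{-(1+d/p)/N}$, and the hypothesis says that this is in $L^{\gamma'}(0,1)$. On a time interval $(0,h)$, the inequalities of H\"older and Young and \eqref{mild} give
\[
\|F\|_{L^1_{t,x}}\lesssim\big(\|u_1\|_{L^\gamma L^p}+\|u_2\|_{L^\gamma L^p}\big)\|u_1-u_2\|_{L^{\gamma'}L^{p'}},\qquad
\|u_1-u_2\|_{L^{\gamma'}L^{p'}}\le\|K\|_{L^{\gamma'}L^{p'}}\|F\|_{L^1_{t,x}} .
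\]
For small $h$ this forces $F=0$ and $u_1=u_2$. Repeating the argument covers any bounded interval. \qed

\section{The scalar equation and its triads}\label{sec3}

If Proposition \ref{key} were false, it would fail along a sequence of pairs $(d,\alpha)$ with $d\to\infty$ and, after extraction,
\[
\ell/d\to\theta\in[0,\tfrac13).
\]
We fix such a sequence and prove the proposition for all its sufficiently late terms. From now on, constants may depend on $\theta$ but not on $d$. Put
\begin{equation}\label{ab}
a:=\sqrt{\frac\theta{1+\theta}}\in[0,\tfrac12),\qquad b:=\sqrt{1-a^2}.
\end{equation}
The letters $k$, $p$ and $q=k-p$ now denote frequencies, with $|k|=1$. We write
\[
P=|p|^N,\quad Q=|q|^N,\quad P_+=\max\{P,Q\},\quad P_-=\min\{P,Q\},\qquad
\cI:=\int_{\R^d}\frac{(|p||q|)^{1-\ell}}{P+Q}\dd p<\infty .
\]

\subsection{The ansatz}
Fix a unit vector $e$. For $\xi$ not parallel to $e$, let
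\[
x_\xi:=\sqrt d\,\frac{e\cdot\xi}{|\xi|},
\]
and let $E_\xi$ be the unit vector in the direction of the projection of $e$ onto $\xi^\perp$. We look for $U$ in the form
\begin{equation}\label{ansatz}
\hat U(t,\xi)=-i\lambda\,|\xi|^{1-\ell}f(t|\xi|^N,x_\xi)\,E_\xi ,
\end{equation}
where $\lambda>0$ and $f(t,x)$ is real and odd in $x$. Such a field is real, divergence-free and of the form \eqref{U}.

For two such functions $f,g$ and $x=x_k\in(-\sqrt d,\sqrt d)$, define
\begin{equation}\label{N}
\cN(f,g)(t,x):=-\frac1{b^2\cI}\int_0^te^{-(t-s)}\int_{\R^d}\chi\,f(sP,x_p)\,g(sQ,x_q)\,(|p||q|)^{1-\ell}\dd p\dd s,
\end{equation}
where
\[
\chi:=\frac{\sqrt d}2\big[(E_k\cdot E_p)(k\cdot E_q)+(E_k\cdot E_q)(k\cdot E_p)\big].
\]
For $|x|\ge\sqrt d$ put $\cN(f,g)=0$. Rotations about $e$ show that \eqref{N} depends on $k$ only through $x_k$. Exchanging $p$ and $q$ shows that $\cN$ is symmetric. Changing the signs of $k,p,q$ shows that $\cN(f,g)$ is odd in $x$.

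For the field \eqref{ansatz}, the vector $\widehat{\B(U,U)}(t,k)$ is orthogonal to $k$ and invariant under all orthogonal maps that fix $e$ and $k$. It is therefore parallel to $E_k$, and
\[
\widehat{\B(U,U)}(t,k)=-i\lambda^2\,\frac{b^2\cI}{(2\pi)^d\sqrt d}\,\cN(f,f)(t,x_k)\,E_k .
\]
By scaling it is enough to check $U=\B(U,U)$ on $|k|=1$. So, provided that $U(1)\in L^2$, this equation holds if for some $\mathfrak m>0$
\begin{equation}\label{eig}
\cN(f,f)=\mathfrak m f,\qquad \lambda=\frac{(2\pi)^d\sqrt d}{\mathfrak m\,b^2\cI}.
\end{equation}

\subsection{Concentration of triads}
Write $p=p_1k+hn$ with $h>0$ and $n$ in the unit sphere $\mathbb S^{d-2}$ of $k^\perp$. Then
\begin{equation}\label{dp}
\mathrm dp=h^{d-3}\,|p||q|\dd|p|\dd|q|\dd n .
\end{equation}
We describe the shape of the triangle by
\[
\rho:=\frac1{|p|+|q|}\in(0,1),\qquad \zeta:=|p|-|q|\in(-1,1).
\]
Let $a_1=k\cdot p/|p|$ and $a_2=k\cdot q/|q|$. Elementary geometry gives
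\begin{equation}\label{geom}
|p|,\,|q|=\frac{1\pm\rho\zeta}{2\rho},\qquad
h^2=\frac{(1-\rho^2)(1-\zeta^2)}{4\rho^2},\qquad
a_1,\,a_2=\frac{\rho\pm\zeta}{1\pm\rho\zeta}.
\end{equation}
The integral \eqref{N} will be dominated by means of the measure
\[
\Pi(\mathrm dp):=\cI^{-1}(|p||q|)^{1-\ell}\,P_+^{-3/4}P_-^{-1/4}\dd p .
\]
Under $\Pi$, the direction $n$ is uniform and independent of $(\rho,\zeta)$. Let
\[
G_\eta:=\{p:\ |\rho-a|\le\eta,\ |\zeta|\le\eta\}.
\]

\begin{lemma}\label{triads}
We have $\Pi(\R^d)\lesssim1$. For each $\eta>0$ there is $c_\eta>0$ such that $\Pi(\R^d\setminus G_\eta)\le e^{-c_\eta d}$ for large $d$.
\end{lemma}

\begin{proof}
Let $\varsigma=N\operatorname{artanh}(\rho\zeta)$, so that
\[
P+Q=2\sqrt{PQ}\cosh\varsigma,\qquad P_+^{3/4}P_-^{1/4}=\sqrt{PQ}\,e^{|\varsigma|/2}.
\]
By \eqref{dp} and \eqref{geom}, the image of $(|p||q|)^{1-\ell}(PQ)^{-1/2}\dd p$ under $(\rho,\zeta)$ is a constant multiple of $H\dd\zeta\,\varpi(\mathrm d\rho)$. Here $\varpi$ is the probability measure proportional to $\rho^{\ell-1}(1-\rho^2)^{(d-3)/2}\dd\rho$, and
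\[
H=(1-\zeta^2)^{(d-3)/2}(1-\rho^2\zeta^2)^{-(d-2+\ell)/2}.
\]
Thus the image of $\Pi$ is
\[
D^{-1}He^{-|\varsigma|/2}\dd\zeta\,\varpi(\mathrm d\rho),\qquad
D:=\iint\frac H{2\cosh\varsigma}\dd\zeta\,\varpi(\mathrm d\rho).
\]
Restricting to $|\zeta|\le1/N$ gives $D\gtrsim1/d$. With $v=\rho|\zeta|$, \eqref{Nlarge} gives
\[
He^{-|\varsigma|/2}\le(1-v^2)^{-(1+\ell)/2}\Big(\frac{1-v}{1+v}\Big)^{N/4}\le1 .
\]

Under $\varpi$, $\rho^2$ has the law of $\Gamma/(\Gamma+\Gamma')$, where $\Gamma$ and $\Gamma'$ are independent Gamma variables of shapes $\ell/2$ and $(d-1)/2$. By Chernoff's bound, $\Gamma/d$ and $\Gamma'/d$ concentrate exponentially fast at $\theta/2$ and $1/2$. Hence $\Pi(|\rho-a|>\eta)$ is exponentially small. In particular so is $\Pi(\rho>1/2)$.

For $\rho\le1/2$ and large $d$,
\[
\frac{\partial\log H}{\partial(\zeta^2)}\le-\frac1{1-\zeta^2}\Big(\frac{d-3}2-\frac{d-2+\ell}8\Big)\le-\frac d4 .
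\]
So $H\le e^{-d\zeta^2/4}$ there, which completes the proof of the second assertion.

For fixed $\rho\le1/2$, the function $\psi(\varsigma):=H\,\mathrm d\zeta/\mathrm d\varsigma=H(1-\rho^2\zeta^2)/(N\rho)$, extended by zero, is even and nonincreasing in $|\varsigma|$. Therefore
\[
\int\psi\,e^{-|\varsigma|/2}\dd\varsigma\lesssim\int_{-1}^1\psi\dd\varsigma\lesssim\int\frac\psi{2\cosh\varsigma}\dd\varsigma .
\]
Integrating in $\rho$ gives $\Pi(\rho\le1/2)\lesssim1$.
\end{proof}

Since $2a<1$, \eqref{geom} allows us to fix $\eta_0>0$, $r_0>1$ and $a_*\in(2a,1)$ such that
\begin{equation}\label{good}
|p|,\,|q|\ge r_0,\qquad |a_1|+|a_2|\le a_*\qquad\text{on }G_{\eta_0}.
\end{equation}
The next lemma will give the smallness condition in \eqref{Fbound}.

\begin{lemma}\label{ratio}
There is $c>0$ such that $\cJ\le e^{-cd}\,\cI$ for large $d$.
\end{lemma}

\begin{proof}
Among triangles with a given product of sides, the equilateral one has the largest area. Thus $h\le\frac{\sqrt3}2(|p||q|)^{2/3}$, and \eqref{dp} gives
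\[
\frac\cJ{|\mathbb S^{d-2}|}\le\Big(\frac{\sqrt3}2\Big)^{d-4}\iint h\,(|p||q|)^{-5/3}\dd|p|\dd|q|\lesssim\Big(\frac{\sqrt3}2\Big)^d .
\]
The last integral is finite, since it is a multiple of $\cJ$ in dimension four.

In the same coordinates, the $d$-th root of the integrand of $\cI/|\mathbb S^{d-2}|$ converges locally uniformly to $h(|p||q|)^{-\theta}\max\{|p|,|q|\}^{\theta-1}$. At $|p|=|q|=r$ this equals $(r^2-\frac14)^{1/2}r^{-1-\theta}$. At $r=1$ its value is $\sqrt3/2$, and its logarithmic derivative is $\frac13-\theta>0$. Integrating over a small fixed neighbourhood of $(r,r)$, with $r$ slightly larger than $1$, proves the lemma.
\end{proof}

\section{The limit map}\label{sec4}

For odd real functions $f,g$ on $\R$ of at most exponential growth, let
\begin{equation}\label{T}
\mathcal T(f,g)(x):=x\,\E\big[f(bY+ax)\,g(bY-ax)\big],\qquad Y\text{ standard Gaussian}.
\end{equation}

\subsection{Spectral representation}
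Put $\kappa:=a^2/(2b^2)<1/6$. For a finite signed measure $\mu$ on $\R$, let
\[
\phi_\mu(x):=x\,e^{\kappa x^2}\int\cos(2ax\omega)\,\mu(\mathrm d\omega).
\]
Let $\tilde f(y):=(2\pi b^2)^{-1/4}e^{-y^2/(4b^2)}f(y)$, and let $F_f$ be $i$ times the unitary Fourier transform of $\tilde f$. It is real and odd. The expectation in \eqref{T} equals
\[
e^{\kappa x^2}\int\tilde f(y+ax)\,\tilde g(y-ax)\dd y .
\]
By Plancherel's theorem,
\begin{equation}\label{rep}
\mathcal T(f,g)=\phi_{\nu(f,g)},\qquad \nu(f,g):=F_fF_g\dd\omega .
\end{equation}
In particular $\nu(f,f)$ is a positive measure of mass $\|\tilde f\|_2^2$.

\subsection{An invariant set}
For large constants $K$ and $M$, let $\cD$ be the set of signed measures $\mu$ with
\begin{equation}\label{D}
\mu(\R)=1,\qquad |\mu|(\R)\le2,\qquad \int e^{|\omega|}\dd|\mu|\le K,\qquad |\phi_\mu(x)|\le2|x|e^{M|x|}\ \text{ for all }x .
\end{equation}
This set is convex and tight. In the weak-$*$ topology it is compact and metrizable. It contains the centered Gaussian measure of variance $1/(4b^2)$, for which $\phi_\mu(x)=x$. The functions $\phi_\mu$ with $\mu\in\cD$ are equicontinuous on bounded sets. We write
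\[
L:=M+1,\qquad \|g\|_*:=\sup_xe^{-L|x|}|g(x)| .
\]
By \eqref{D}, $\|\phi_\mu\|_*\le2$, and $\mu\mapsto\phi_\mu$ is continuous from $\cD$ to this norm.

\begin{lemma}\label{inv}
One can choose $K$, $M$ and $\eta_1,\mathfrak m_0>0$, depending only on $a$, with the following property. If $\mu\in\cD$ and $g$ is odd with $\|g\|_*\le\eta_1$, then $\nu:=\nu(\phi_\mu,\phi_\mu+g)$ satisfies
\[
\nu(\R)\ge\mathfrak m_0,\qquad \nu/\nu(\R)\in\cD .
\]
\end{lemma}

\begin{proof}
Write $\phi=\phi_\mu$ and $\nu_0=\nu(\phi,\phi)$, and let $\mu_0=\nu_0/\nu_0(\R)$. Until the last step, constants are independent of $K$ and $M$.

\smallskip\noindent{\bf Mass.}
Jensen's inequality gives $\int|\omega|\dd|\mu|\le2\log K$. Hence $\int\cos(2ax\omega)\dd\mu\ge1-2|x|\log K$, and
\begin{equation}\label{lower}
\phi(x)\ge x/2\qquad\text{for }0\le x\le(4\log K)^{-1}.
\end{equation}
It follows that $\nu_0(\R)=\|\tilde\phi\|_2^2\gtrsim(\log K)^{-3}$, and $\mu_0$ is a probability measure.

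\smallskip\noindent{\bf Tails.}
Since $\kappa<1/(4b^2)$, we have
\[
F_\phi(\omega)=\int\big[\psi(\omega-2a\omega')+\psi(\omega+2a\omega')\big]\,\mu(\mathrm d\omega'),
\]
where $\psi$ is a fixed multiple of the derivative of a Gaussian. The inequalities of Minkowski and H\"older give
\begin{equation}\label{tails}
\|e^{r|\omega|}F_\phi\|_2\lesssim\int e^{2ar|\omega'|}\dd|\mu|\lesssim K^{2ar},\qquad r\in\{\tfrac12,1\}.
\end{equation}
With $r=1/2$ this yields $\int e^{|\omega|}\dd\mu_0\lesssim K^{2a}(\log K)^3$. As $2a<1$, we can fix $K$ so large that
\[
\int e^{|\omega|}\dd\mu_0\le K/2 .
\]

\smallskip\noindent{\bf Growth.}
We claim that $|\phi_{\mu_0}(x)|\le|x|e^{M|x|}$ if $M$ is large. For $|x|\le M$ this follows from $|\phi_{\mu_0}(x)|\le|x|e^{\kappa x^2}$. For larger $|x|$ we use both bounds
\[
|\phi(y)|\le2|y|e^{M|y|},\qquad |\phi(y)|\le2|y|e^{\kappa y^2}.
\]
They give, respectively,
\[
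|\phi(bY+ax)\,\phi(bY-ax)|\le
\begin{cases}
4x^2e^{2aM|x|},&|bY|\le a|x|,\\
4Y^2e^{2a^2Y^2},&|bY|>a|x|.
\end{cases}
\]
The second expression has finite expectation because $2a^2<1/2$. Thus
\[
|\phi_{\mu_0}(x)|\lesssim(\log K)^3\,|x|(1+x^2)e^{2aM|x|}.
\]
This proves the claim for $|x|\ge M$ once $M$ is large. We fix such an $M$, with also $2aL\le M$.

\smallskip\noindent{\bf Perturbation.}
By \eqref{tails} with $r=1$ and by \eqref{T},
\[
\int e^{|\omega|}\dd|\nu(\phi,g)|\le\|e^{|\omega|}F_\phi\|_2\|\tilde g\|_2\le C\|g\|_*,\qquad
|\mathcal T(\phi,g)(x)|\le C\|g\|_*\,|x|e^{2aL|x|},
\]
where $C$ now depends on $K$ and $M$. The measure $\mu_0$ satisfies each of the three inequalities in \eqref{D} with half the allowed constant. So the normalization of $\nu=\nu_0+\nu(\phi,g)$ satisfies them if $\eta_1$ is small.
\end{proof}

\section{Verification of the main construction}\label{sec5}

Let $w(t):=\min\{t^{-1/4},t^{-1}\}$. Let $\cY$ be the Banach space of real Borel functions on $(0,\infty)\times\R$ that are odd in $x$ and satisfy
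\[
\|f\|:=\sup_{t>0}\frac{\|f(t,\cdot)\|_*}{w(t)}<\infty .
\]
For $\mu\in\cD$ let $\Phi_\mu(t,x):=e^{-t}\phi_\mu(x)$, so that $\|\Phi_\mu\|\le2$. For $g\in\cY$ define the time average
\[
\bar g(x):=\cI^{-1}\int_{\R^d}\int_0^\infty e^{-sP}g(sQ,x)\dd s\,(|p||q|)^{1-\ell}\dd p .
\]
By the definition of $\cI$, $\bar\Phi_\mu=\phi_\mu$. The error made in replacing $\cN$ by $\mathcal T$ is
\[
\mathcal E_\mu g:=\cN(\Phi_\mu,g)-e^{-t}\,\mathcal T(\phi_\mu,\bar g).
\]

\subsection{Comparison with the limit map}

\begin{lemma}\label{approx}
For large $d$ and $f,g\in\cY$, we have $\|\bar g\|_*\lesssim\|g\|$ and
\begin{equation}\label{Nbound}
|\cN(f,g)(t,x)|\lesssim\|f\|\,\|g\|\,\min\{1,t^{-1}\}\,(1+|x|)\,e^{a_*L|x|}.
\end{equation}
In particular $\|\cN(f,g)\|\lesssim\|f\|\,\|g\|$. Moreover,
\[
\varepsilon_d:=\sup_{\mu\in\cD}\|\mathcal E_\mu\|_{\cY\to\cY}\longrightarrow0\qquad\text{as }d\to\infty .
\]
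\end{lemma}

\begin{proof}
\noindent{\bf Time integrals.}
Let $w_1(\tau):=\tau^{-1/4}w(\tau)=\min\{\tau^{-1/2},\tau^{-5/4}\}$. This function is integrable and at most $1/\tau$. Using $w(sP_-)\le(sP_-)^{-1/4}$, we get
\begin{equation}\label{dom}
\cI^{-1}(|p||q|)^{1-\ell}\,w(sP)\,w(sQ)\dd p\dd s\le\Pi(\mathrm dp)\,P_+w_1(sP_+)\dd s .
\end{equation}
Since $e^{-t}\le w(t)$, Lemma \ref{triads} gives the bound on $\bar g$. Splitting at $s=t/2$, we also find
\begin{equation}\label{time}
\int_0^te^{-(t-s)}P_+w_1(sP_+)\dd s\lesssim
\begin{cases}
\min\{1,t^{-1}\}&\text{for all }p,\\
\min\{1,t^{-5/4}\}&\text{if }P_+\ge1 .
\end{cases}
\end{equation}

\smallskip\noindent{\bf Angular integrals.}
Let $y:=\sqrt d\,e\cdot n$ and $b_i:=(1-a_i^2)^{1/2}$. With $x=x_k$,
\begin{equation}\label{xpq}
x_p=a_1x+b_1y,\qquad x_q=a_2x-b_2y,\qquad
\sqrt d\;k\cdot E_q=\frac{x-a_2x_q}{(1-x_q^2/d)^{1/2}},
\end{equation}
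and similarly for $k\cdot E_p$. When $x_q^2>d/2$ we use $\sqrt d\,|k\cdot E_q|\le\sqrt2\,|x_q|$ instead. In all cases $|\chi|\lesssim|x|+|y|$.

When $n$ is uniform, $y$ has a density proportional to $(1-y^2/(d-x^2))_+^{(d-4)/2}$. So each exponential moment of $y$ is bounded uniformly in $d$ and $x$. Writing $\E_n$ for the average over $n$, we obtain
\[
\E_n\big[|\chi|\,e^{L|x_p|+L|x_q|}\big]\lesssim(1+|x|)\,e^{(|a_1|+|a_2|)L|x|}.
\]
On $G_{\eta_0}$ the exponent is at most $a_*L|x|$, by \eqref{good}. Elsewhere it is at most $2L\sqrt d$, and
\[
e^{2L\sqrt d}\,\Pi(\R^d\setminus G_{\eta_0})\longrightarrow0
\]
by Lemma \ref{triads}. Combining this with \eqref{dom} and \eqref{time} gives
\begin{equation}\label{refined}
|\cN(f,g)(t,x)|\lesssim\|f\|\,\|g\|\,\big(\min\{1,t^{-5/4}\}+o(1)\min\{1,t^{-1}\}\big)(1+|x|)\,e^{a_*L|x|},
\end{equation}
which implies \eqref{Nbound}.

\smallskip\noindent{\bf Reduction to a compact set.}
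Let $\|g\|\le1$, $\mu\in\cD$ and $\phi=\phi_\mu$. We have $|\mathcal T(\phi,\bar g)(x)|\lesssim|x|e^{2aL|x|}$. Together with \eqref{refined}, this shows that $|\mathcal E_\mu g|/(w(t)e^{L|x|})$ is as small as we wish outside the set
\[
R^{-1}\le t\le R,\qquad |x|\le R,
\]
if $R$ and $d$ are large. It remains to show that $\mathcal E_\mu g\to0$ uniformly on this set, for fixed $R$. All the limits below are uniform in $t$, $x$, $\mu$ and $g$.

\smallskip\noindent{\bf Passage to the limit.}
By Lemma \ref{triads} there are $\eta_d\to0$ with $\Pi(\R^d\setminus G_{\eta_d})\to0$. By \eqref{dom}, restricting the $p$-integrals in $\cN(\Phi_\mu,g)$ and in $\bar g$ to $G_{\eta_d}$ changes $\mathcal E_\mu g$ by $o(1)$.

On $G_{\eta_d}$ we have $P_+\ge r_0^N\to\infty$. Substitute $\tau=sP_+$ and use the integrability of $w_1$. We may then replace $e^{-(t-s)}\mathbf 1_{s\le t}$ in \eqref{N} by $e^{-t}$, again at a cost $o(1)$. In view of the definition of $\bar g$, it now suffices to prove that
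\begin{equation}\label{angular}
\E_n\big[\chi\,\phi(x_p)\,\psi(x_q)\big]=-b^2\,\mathcal T(\phi,\psi)(x)+o(1),
\end{equation}
uniformly over the triangles in $G_{\eta_d}$ and over odd $\psi$ with $\|\psi\|_*\le1$.

The function $\psi$ need not be continuous, so we take $y'=x_q$ as the variable of integration. The exponential moments of $y$ make the contribution of large $|y'|$ uniformly small. On $G_{\eta_d}$ we have $a_i\to a$ and $b_i\to b>0$. Hence, uniformly for bounded $y'$:
\begin{itemize}
\item the density of $x_q$ converges to that of $ax-bY$;
\item $x_p\to2ax-y'$ by \eqref{xpq}, so $\phi(x_p)-\phi(2ax-y')\to0$ by equicontinuity;
\item $E_k$, $E_p$ and $E_q$ are within $O(d^{-1/2})$ of $e$, so \eqref{xpq} gives
\[
\chi=x-\tfrac a2(x_p+x_q)+o(1)=b^2x+o(1).
\]
\end{itemize}
The left side of \eqref{angular} is therefore $b^2x\,\E[\phi(ax+bY)\,\psi(ax-bY)]+o(1)$. Since $\psi$ is odd, this is the right side.
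\end{proof}

\subsection{The fixed point}
For $\mu\in\cD$ and $g\in\cY$ with $\|g\|\le\eta$, let
\[
\nu:=\nu(\phi_\mu,\phi_\mu+2\bar g),\qquad \mathfrak m:=\nu(\R),
\]
and define
\begin{equation}\label{map}
\mu':=\frac\nu{\mathfrak m},\qquad
g':=\frac1{\mathfrak m}\big[\mathcal E_\mu(\Phi_\mu+2g)+\cN(g,g)\big].
\end{equation}
If $\eta$ is small, Lemmas \ref{inv} and \ref{approx} give $\mathfrak m\ge\mathfrak m_0$ and $\mu'\in\cD$. The number $\mathfrak m$ is a Lipschitz function of $g$, uniformly in $d$ and $\mu$. Therefore
\[
\|g'\|\le C(\varepsilon_d+\eta^2),
\]
and $g\mapsto g'$ has Lipschitz constant at most $C(\varepsilon_d+\eta)$. Here $C$ does not depend on $d$, $\mu$ or $\eta$.

Fix $\eta$ small and then take $d$ large. For each $\mu\in\cD$, the map $g\mapsto g'$ is a contraction of the ball of radius $\eta$. Its fixed point $g_\mu$ depends continuously on $\mu$, because $\phi_\mu$ does so in the norm $\|\cdot\|_*$. The map $\mu\mapsto\mu'$, evaluated at $g=g_\mu$, is then a continuous self-map of $\cD$. By the Schauder--Tychonoff theorem it has a fixed point $\mu$.

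Let $g=g_\mu$ and $f=\Phi_\mu+g$. By \eqref{rep}, \eqref{map} and $\bar\Phi_\mu=\phi_\mu$,
\[
\cN(f,f)=e^{-t}\,\mathcal T(\phi_\mu,\phi_\mu+2\bar g)+\mathcal E_\mu(\Phi_\mu+2g)+\cN(g,g)
=\mathfrak m\,\Phi_\mu+\mathfrak m\,g=\mathfrak mf .
\]

\subsection{Proof of Proposition \ref{key}}
Define $U$ by \eqref{ansatz}, with this $f$ and with $\lambda$ given by \eqref{eig}. Let $V=U(1)$. Since $f=\mathfrak m^{-1}\cN(f,f)$ and $|x_\xi|\le\sqrt d$, \eqref{Nbound} gives the first inequality in \eqref{Fbound} with
\[
A=C\sqrt d\,e^{L\sqrt d}\,\cI^{-1}.
\]
By Lemma \ref{ratio},
\[
A\cJ\le C\sqrt d\,e^{L\sqrt d-cd}\le\frac1{100}
\]
for large $d$.

The bound \eqref{Fbound} shows that $V\in L^2$. Indeed, $|\xi|^{2-2\ell}$ is integrable near zero because $2N>d+2$, and $\hat V=O(|\xi|^{-d-1})$ at infinity. So \eqref{eig} gives $U=\B(U,U)$.

Finally, let $1\le t\le2$ and $(8\log K)^{-1}\le x\le(4\log K)^{-1}$. By \eqref{lower},
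\[
f(t,x)\ge\frac{e^{-2}}{16\log K}-\eta\,e^{L}>0,
\]
provided that $\eta$ was chosen small enough. Hence $V\ne0$. This proves Proposition \ref{key}, and with it Theorems \ref{main} and \ref{selfsim} and Corollary \ref{cor}. \qed

\end{document}
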